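\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[unicode]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
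\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\rU}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\R}{R}
\let\Re\undefined
\DeclareMathOperator{\Re}{Re}

\begin{document}

\title[A uniform Ramanujan bound for cusp forms]{Fourier--Jacobi representations and a uniform Ramanujan bound for cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every local component of a unitary cuspidal automorphic representation of a quasi-split reductive group over a number field has matrix coefficients in $L^{4+\eps}$ modulo the centre. This extends Selberg's bound $3/16$ to all quasi-split groups and all places, and $4$ is the least exponent for which the statement is true. For an arbitrary reductive group the same bound holds on every quasi-split semisimple subgroup. It follows that the Arthur $\SL_2$ of a cusp form on a quasi-split group is at most half as large as the principal one.
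\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a connected semisimple group over a number field $F$ and let $\pi=\otimes_v\pi_v$ be an irreducible cuspidal automorphic representation of $G(\AA)$. Reductive groups and metaplectic groups are included in the body of the article. A unitary representation is called \emph{almost $L^p$} if the matrix coefficients of a dense set of vectors lie in $L^{p+\eps}$ for every $\eps>0$. By \cite{CHH}, almost $L^2$ means tempered. The examples of Howe and Piatetski-Shapiro \cite{HPS} show that $\pi_v$ need not be tempered. The Ramanujan problem for the full cuspidal spectrum asks how far from tempered it can be. See \cite{Sar} and \cite{JL}.

For a classical group, the failure is measured by the integers $b_i$ in the global $A$-parameter $\boxplus_i(\tau_i,b_i)$ of $\pi$ \cite{Art}. Wu \cite{Wu} bounded these integers by means of theta correspondence and poles of Eisenstein series, extending a result of Jiang and Liu \cite{JL}. For $G=\Sp_{2n}$, her theorem says that a factor $(\chi,b)$ satisfies $b\le n+1$, whereas the trivial representation has $b=2n+1$. Thus the exponent $(b-1)/2$ of a cusp form is at most one half of that of the trivial representation. Selberg's bound $\lambda_1\ge 3/16$ \cite{Sel} is the same assertion for the exponents of Maass forms. We prove that it holds for every quasi-split group, at every place and in every direction of the Weyl chamber.

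\begin{thm}[Theorem~\ref{thm:main}]\label{thm:A}
Let $\pi$ be cuspidal and let $v$ be any place of $F$. If $G$ is quasi-split over $F$, then $\pi_v$ is almost $L^4$. Equivalently, $\pi_v\otimes\overline{\pi_v}$ is tempered. For arbitrary $G$, the restriction of $\pi_v$ to $H(F_v)$ is almost $L^4$ for every quasi-split semisimple $F$-subgroup $H$ of $G$.
\end{thm}

There is no hypothesis of genericity, algebraicity or ramification. The exponent $4$ is attained on $\Sp_4$ over every number field, and on $\Sp_{2n}$ over $\QQ$ for every even $n$. See Remark~\ref{rmk:sharp}. With $\rho$ the half sum of the positive roots, the theorem has the following classical form.

\begin{thm}[Corollary~\ref{cor:Hecke}]
Let $G$ be quasi-split.
\begin{enumerate}
\item The Hecke operator $T$ of a double coset of a hyperspecial subgroup of $G(F_v)$ has norm at most $C(\deg T)^{3/4}$ on the space of cusp forms, where $C$ depends only on $G$.
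\item If $F=\QQ$ and $G$ is simply connected, then every cuspidal eigenvalue of the Laplacian on a congruence quotient of the symmetric space of $G(\RR)$ is at least $\frac34|\rho|^2$.
\end{enumerate}
\end{thm}

We deduce a bound on the Arthur $\SL_2$ of a cusp form on any quasi-split group (Corollary~\ref{cor:Arthur}). We also show that $4$ is a threshold for the whole discrete spectrum, in the following sense.

\begin{thm}[Theorem~\ref{thm:purity}]\label{thm:C}
Let $G$ be quasi-split, simply connected and absolutely almost simple. If an irreducible representation in the discrete spectrum of $G$ is almost $L^4$ at one place, then it is almost $L^4$ at every place.
\end{thm}

We compare these statements with earlier work. For $\GL_n$, where cusp forms are generic, much stronger bounds are known \cite{LRS,BB}. For Siegel cusp forms of degree $n$, Duke, Howe and Li \cite{DHL} obtained the exponent $6$, and the exponent $4$ when $n$ is a power of $2$. The results of \cite{JL,Wu} on classical groups rest on the endoscopic classification, which is not available for general $G$. For split $E_6$, $E_7$ and $E_8$, the earlier bounds that we know for all cusp forms are local ones \cite{LZ,Oh,LS,Sal2}. They concern all non-trivial unitary representations, or all but the minimal one, whose exponent is $8$, $9$ and $29/3$ respectively. Theorem~\ref{thm:C} is related to the theorem of Bardestani and Salmasian \cite{BS} that the local components of an automorphic representation have equal rank.

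Here is an outline of the proof. The highest root of $G$ defines a parabolic subgroup whose unipotent radical is a Heisenberg group. Let $M$ be the derived group of its Levi subgroup. Removing the Weil representation from a unitary representation $\sigma$ of $G(F_v)$ leaves a unitary representation $\sigma^\flat$ of a double cover of $M(F_v)$. This construction comes from the theory of rank \cite{How,LS,Sal1}. Our main local result, Theorem~\ref{thm:local}, says that $\sigma$ is almost $L^4$ if and only if $\sigma^\flat$ is. The reason is that, in the directions orthogonal to the highest root, the Weil representation decays at exactly half the rate $\rho_G-\rho_M$.

Two difficulties have to be overcome. The estimate for the Weil representation degenerates as its central character tends to the trivial one. We deal with this by an argument that improves any exponent larger than $4$. Also, for relative root systems of type $C_n$, $BC_n$ and $G_2$, one edge of the Weyl chamber is orthogonal to no conjugate of the highest root. We show that decay along the other edges forces decay along this one.

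Globally, the method of Burger and Sarnak \cite{BuS} shows that $\sigma\mapsto\sigma^\flat$ preserves weak containment in the automorphic spectrum. Iterating, we arrive at $\SL_2$, $\Mp_2$ and $\SU_3$, where the required bound follows from the work of Gelbart--Jacquet, Waldspurger and Rogawski. No other case of functoriality is used. It remains to exclude invariant vectors at each step. For this we extend Li's theorem on the non-existence of singular cusp forms \cite{Li} to all groups, using a theorem of Gomez, Gourevitch and Sahi \cite{GGS}.

The article is organised as follows. Section~\ref{sec:notation} fixes notation. Sections~\ref{sec:decay} and~\ref{sec:FJ} are local, and treat decay of matrix coefficients and the representation $\sigma^\flat$. The global induction is carried out in Section~\ref{sec:families}. In Section~\ref{sec:cusp} we show that cusp forms are non-singular and prove the main theorem. Section~\ref{sec:appl} contains the applications.

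\section{Notation}\label{sec:notation}

We write $\AA$ for the adele ring of the number field $F$, and $[J]=J(F)\backslash J(\AA)$ for an $F$-group $J$. By $k$ we mean a local field of characteristic zero with its normalised absolute value. From now on $H$ denotes a simply connected quasi-split semisimple group over $k$ or $F$. We call $H$ \emph{simple} if it is absolutely almost simple. Gothic letters denote Lie algebras and $\cU$ denotes the enveloping algebra. Estimates containing $\eps$ hold for every $\eps>0$.

A \emph{cover} $\til H$ is a topological central extension by $\mu_2$ of $H(k)$, or of $H(\AA)$ with a splitting over $H(F)$. The trivial extension is allowed. All representations are unitary and genuine, and act on separable Hilbert spaces. Unipotent subgroups lift canonically. As $H(k)$ is perfect, an element that commutes with $H(k)$ in a larger group also commutes with it in any cover. We write $\sigma(g)$ for $g\in H(k)$ by means of a Borel section. The resulting signs do not affect our estimates. We write $\sigma\prec\tau$ for weak containment, which means that $\|\sigma(f)\|\le\|\tau(f)\|$ for all $f\in L^1$. Almost every component of a direct integral is weakly contained in it.

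Fix a Borel subgroup of $H$, with unipotent radical $N$ and maximal split torus $A$. Let $W$ be the relative Weyl group, let $\fa=X_*(A)\otimes\RR$ and let $\rho\in\fa^*$ be the half sum of the positive roots, counted with multiplicity. By a \emph{fundamental coweight} we mean a non-zero cocharacter on an edge of the dominant chamber. For a representation $V$ of $A$, put
\[
\rho_V(X)=\tfrac14\sum_\alpha|\alpha(X)|,\qquad X\in\fa,
\]
where $\alpha$ runs over the weights of $V$ with multiplicity. Thus $\rho_\fh$ is $W$-invariant and equals $\rho$ on the dominant chamber.

Over $k$, fix a maximal compact subgroup $K$ in good position with respect to $A$, special if $k$ is non-archimedean. Let $Y(g)\in\fa$ be the Cartan projection, normalised by $Y(X(t))=X\log|t|$ for $X$ dominant and $|t|\ge1$. It changes by a bounded amount when $g$ is multiplied on either side by an element of a compact set. For dominant $\lambda\in\fa^*$, the spherical function $\varphi_\lambda$ is positive and satisfies
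\begin{equation}\label{eq:spherical}
e^{(\lambda-\rho)(Y(g))}\ll\varphi_\lambda(g)\ll e^{(\lambda-\rho+\eps\rho)(Y(g))}.
\end{equation}

We often use the factorisation theorem of Dixmier and Malliavin \cite{DM}, which is trivial for non-archimedean $k$. Given a closed subgroup $J$ of $\til H$, every $f\in C_c^\infty(\til H)$ is a finite sum of convolutions $h*f'$ with $h\in C_c^\infty(J)$ and $f'\in C_c^\infty(\til H)$, and likewise with the order reversed.

Suppose that $H$ is simple. The highest root $\beta$ is defined over the ground field. Its root group $Z$ has dimension one and lies in a subgroup $H_\beta\cong\SL_2$. If $H\ne H_\beta$, then $\beta^\vee$ defines a parabolic subgroup whose unipotent radical $U$ is a Heisenberg group with centre $Z$. Let $V=U/Z$, a symplectic space. Let $M$ be the derived group of the centraliser of $\beta^\vee$. It is simply connected and quasi-split, and $N=N_M\ltimes U$. The absolute types are as follows.
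\begin{equation}\label{eq:types}
\begin{array}{c|ccccccccc}
H&A_n&B_n&C_n&D_n&E_6&E_7&E_8&F_4&G_2\\ \hline
M&A_{n-2}&A_1B_{n-2}&C_{n-1}&A_1D_{n-2}&A_5&D_6&E_7&C_3&A_1
\end{array}
\end{equation}
The grading of $\fh$ by $\beta^\vee$ gives
\begin{equation}\label{eq:half}
\rho_\fh(X)=\rho_\fm(X)+2\rho_V(X)\qquad\text{if }\beta(X)=0.
\end{equation}

\section{Decay of Matrix Coefficients}\label{sec:decay}

In this section and the next, $H$ is defined over $k$ and $\sigma$ is a representation of $\til H$. For a cocharacter $X$ of $A$, let $d_\sigma(X)$ be the supremum of the numbers $d$ such that
\[
\|\sigma(f_2)\sigma(X(t))\sigma(f_1)\|=O(|t|^{-d})\qquad(|t|\to\infty)
\]
for all $f_1,f_2\in C_c^\infty(\til H)$. The function $d_\sigma$ is $W$-invariant and homogeneous. If $\tau\prec\sigma$, then $d_\tau\ge d_\sigma$.

\begin{lem}\label{lem:edges}
Let $\pi$ be irreducible and let $\mu\in\fa^*$. If $d_\pi(X)\ge\mu(X)$ for all fundamental coweights $X$, then the $K$-finite matrix coefficients of $\pi$ are $O(e^{-(\mu-\eps\rho)(Y(g))})$.
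\end{lem}

\begin{proof}
Let $k$ be non-archimedean. Let $e$ be the projection onto the vectors fixed by a small compact open subgroup with an Iwahori factorisation. The map $a\mapsto e\pi(a)e$ is multiplicative, up to sign, on the dominant elements of $A(k)$. Up to factors in a fixed compact set on both sides, every $g$ is a product of elements $X(t)$ with $|t|\ge1$, one for each edge. The claim follows.

Let $k$ be archimedean. A $K$-finite vector and its translates are of the form $\pi(f)u$. Hence a $K$-finite coefficient is $O(|t|^{-\mu(X)+\eps})$ at $aX(t)$, for every fixed regular dominant $a$. Inserting this in Harish-Chandra's expansion and varying $a$, we see that every exponent of the coefficient has real part at most $-\mu(X)$ on $X$. By \cite[Section~7]{CM}, such inequalities for the exponents imply the stated bound on the closed chamber.
\end{proof}

\begin{lem}\label{lem:Herz}
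Let $\lambda\in\fa^*$ be dominant with $-\lambda\in W\lambda$. The following are equivalent.
\begin{enumerate}
\item Let $\Phi$ be a measurable function on $H(k)$ with values in the bounded operators of a Hilbert space, and suppose that $\|\Phi\|\le h$ with $h\in C_c(K\backslash H(k)/K)$. Then
$\|\int\sigma(g)\otimes\Phi(g)\,dg\|\le\int h\varphi_\lambda$.
\item $d_\sigma(X)\ge(\rho-\lambda)(X)$ for all fundamental coweights $X$.
\item The vectors $u$ with $|\langle\sigma(g)u,u\rangle|\ll\varphi_{\lambda+\eps\rho}(g)$ span a dense subspace.
\end{enumerate}
\end{lem}

\begin{proof}
The map $h\mapsto\int h\varphi_\lambda$ is a character of the algebra of bi-$K$-invariant functions, and $\varphi_\lambda(g^{-1})=\varphi_\lambda(g)$. The same holds for $\lambda+\eps\rho$.

Assume (3). Let $T$ be the operator in (1) and put $c=\int h\varphi_{\lambda+\eps\rho}$. For $w=u\otimes\xi$ with $u$ as in (3), we have, uniformly in $n$,
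\[
\langle(T^*T)^nw,w\rangle\ll\int(h^**h)^{*n}\varphi_{\lambda+\eps\rho}=c^{2n}.
\]
So the spectral measure of $T^*T$ at $w$ is supported in $[0,c^2]$. Such $w$ span a dense subspace, whence $\|T\|\le c$. Letting $\eps\to0$ gives (1).

Assume (1). Let $h_1,h_2$ be bounded with compact support and let $\|\Phi(x,y)\|\le1$. Choose a bi-$K$-invariant majorant $h$ of $|h_1|$ and $|h_2|$, and apply (1) with $h*\delta_g*h$. We get
\begin{equation}\label{eq:Herz}
\Bigl\|\iint h_2(x)h_1(y)\,\sigma(xgy)\otimes\Phi(x,y)\,dx\,dy\Bigr\|\ll\varphi_\lambda(g),
\end{equation}
with a constant depending only on $h_1$, $h_2$ and $\lambda$. With $\Phi=1$, this gives (2) and (3).

Assume (2). Every irreducible $\pi\prec\sigma$ satisfies (2). It satisfies (3) by Lemma~\ref{lem:edges}, and hence (1). Property (1) passes to direct integrals.
\end{proof}

\begin{rmk}
The passage from (3) to (1) is the spectral radius argument of \cite{CHH}, in an operator-valued form. See \cite{Cow} for majorisation by general spherical functions.
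\end{rmk}

We say that $\sigma$ is \emph{bounded by $\lambda$} if these conditions hold. This property passes to direct integrals and to weakly contained representations. By (2), (3) and factorisation, a representation of a product $H_1\times H_2$ is bounded by $(\lambda_1,\lambda_2)$ if and only if its restriction to each $H_i$ is bounded by $\lambda_i$.

Let $\kappa(\sigma)$ be the largest $\kappa\in[0,1]$ such that $\sigma$ is bounded by $(1-\kappa)\rho$. It is the minimum of $1$ and of the ratios $d_\sigma(X)/\rho(X)$ over the fundamental coweights. If $\kappa(\sigma)>0$, then all matrix coefficients of $\sigma$ vanish at infinity. By \eqref{eq:spherical} and \cite[Theorems~1 and~2]{CHH},
\[
\kappa(\sigma)\ge\half\iff\sigma\text{ is almost }L^4\iff\sigma\otimes\bar\sigma\text{ is tempered}.
\]

\begin{lem}\label{lem:positive}
Let $H$ be simple. If $\kappa(\sigma|_{H_\beta})>0$, then $\kappa(\sigma)>0$.
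\end{lem}

\begin{proof}
A fundamental coweight $X$ has $\beta(X)>0$, and $2X=\beta(X)\beta^\vee+X'$ where $X'(t)$ commutes with $H_\beta$. Factorising $f_1$ and $f_2$ through $H_\beta$, we find that $d_\sigma(2X)\ge\beta(X)\kappa(\sigma|_{H_\beta})$.
\end{proof}

The next proposition says that, up to the exponent $4$, decay can be tested on the hyperplane $\beta=0$.

\begin{prop}\label{prop:test}
Let $H$ be simple of $k$-rank at least $2$ and let $0<\kappa\le\half$. If $d_\sigma(X)\ge\kappa\rho_\fh(X)$ for all cocharacters $X$ with $\beta(X)=0$, then $\kappa(\sigma)\ge\kappa$.
\end{prop}

\begin{proof}
We may assume that $\sigma=\pi$ is irreducible. If the relative root system is reduced and has at least two long simple roots, then every fundamental coweight is orthogonal to a conjugate of $\beta$, and we are done. Two cases remain.

\emph{Type $C_n$ or $BC_n$.} Here $H$ is $\Sp_D$ or $\SU_D$, with $n=\lfloor D/2\rfloor\ge2$. The fundamental coweights are $X_j=(1^j,0^{n-j})$, and $\rho(X_j)$ equals $\half j(D+1-j)$ or $j(D-j)$ respectively. The hypothesis applies to $X_j$ for $j<n$.

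Decompose the underlying space as an orthogonal sum of spaces of dimensions $D_1$ and $D_2$ and Witt indices $n_i=\lfloor D_i/2\rfloor$, where $D_1-D_2$ is $0$, $1$ or $2$ according as $D\equiv0$, $\pm1$ or $2\pmod 4$. Then $n_1+n_2=n$ and $1\le n_i<n$. We get a subgroup $H_1\times H_2$ of $H$ containing $A$, and $X_n=(X_{n_1},X_{n_2})$. With $\rho_i$ attached to $H_i$, we have for $j\le n_i$
\[
\rho_i(X_j)-\half\rho(X_j)=
\begin{cases}
\frac14j(2D_i-D+1-j),&\text{if }H=\Sp_D;\\[2pt]
\frac12j(2D_i-D-j),&\text{if }H=\SU_D.
\end{cases}
\]
Put $\lambda_1=(\half,0,\dots,0)$ if $D_1-D_2=2$, put $\lambda_1=0$ otherwise, and put $\lambda_2=0$. Then $(\rho_i-\lambda_i)(X_j)\le\half\rho(X_j)$ for $j\le n_i$.

Apply Lemma~\ref{lem:edges} with $\mu(X_j)=\kappa\rho(X_j)$ for $j<n$ and $\mu(X_n)=0$. Up to a bounded error, the Cartan projection in $H$ of an element of $H_i$ is a non-negative combination of $X_1,\dots,X_{n_i}$. Hence the $K$-finite vectors of $\pi$ satisfy condition (3) of Lemma~\ref{lem:Herz} on $H_i$, for the dominant weight $(1-2\kappa)\rho_i+2\kappa\lambda_i$. Factorising through $H_1\times H_2$, we obtain
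\[
d_\pi(X_n)\ge2\kappa\sum_{i=1}^2(\rho_i-\lambda_i)(X_{n_i}).
\]
The sum equals $\half\rho(X_n)+\half\lfloor n/2\rfloor$ for $\Sp_D$ and $\half\rho(X_n)$ for $\SU_D$. Thus $d_\pi(X_n)\ge\kappa\rho(X_n)$.

\emph{Type $G_2$.} Here $H$ is split of type $G_2$ or trialitarian of type $D_4$. The short root groups are isomorphic to a field $E$ of degree $m=1$ or $m=3$ over $k$. Let $\gamma$ be a short root orthogonal to $\beta$. The fundamental coweights are conjugate to multiples of $\gamma^\vee$ and of $X=\beta^\vee+\gamma^\vee$, and $\rho_\fh(X)=2m+4$. The hypothesis applies to $\gamma^\vee$. Suppose that $\kappa_0=\kappa(\pi)$ is smaller than $\kappa$. We will show that
\begin{equation}\label{eq:G2}
d_\pi(X)\ge1+(2m+2)\kappa_0.
\end{equation}
As $\kappa_0<\half$, the right side exceeds $\kappa_0\rho_\fh(X)$, contrary to the definition of $\kappa_0$.

The root groups on which $\gamma^\vee$ has weight $2$ or $3$ form an abelian group $C=E\times k^2$. The group $H_\beta$ centralises $E$ and acts on $k^2$ by its standard representation. All weights of $X$ on $C$ are at least $2$. We claim that
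\begin{equation}\label{eq:Cartan}
e^{\rho(Y(g))}\gg|x|_E^2\,\|z\|^2\qquad\text{for }g=(x,z)\in C.
\end{equation}
The left side is comparable to the product of the norms of $g$ in the absolute fundamental representations. In the representation of dimension $7$ of $G_2$, the component of $g$ of $\gamma^\vee$-weight $4$ is a non-zero multiple of $x^2$. In the three representations of dimension $8$ of $D_4$, these components are non-zero multiples of $x_2x_3$, $x_1x_3$ and $x_1x_2$, where the $x_i$ are the conjugates of $x$. This accounts for $|x|_E^2$. After conjugation by a maximal compact subgroup of $H_\beta(k)$, the element $z$ lies in a single root group, with root $\alpha$ say. Then the entry of $\Ad(g)$ from $\fh_{-\alpha}$ to $\fh_\alpha$ is a non-zero multiple of $z^2$. This proves \eqref{eq:Cartan}.

Let $P_r$ be the spectral projection of $\pi|_C$ for the ball of radius $r$ in the dual of $C$. Choose a Schwartz function $\eta$ on $C$ whose Fourier transform is non-negative and is at least $1$ on a large ball. Let $\eta_r$ be its $L^1$-normalised dilate by a scalar of size about $1/r$, so that $P_r\le\pi(\eta_r)$. The function $(|x|_E\|z\|)^{-2\kappa_0}$ is locally integrable and homogeneous of degree $-(2m+2)\kappa_0$. So \eqref{eq:Herz} and \eqref{eq:Cartan} give, for $f\in C_c^\infty(\til H)$ and $r\le1$,
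\begin{equation}\label{eq:mass}
\|P_r\pi(f)\|^2\le\|\pi(f)^*\pi(\eta_r)\pi(f)\|\ll r^{(2m+2)\kappa_0-\eps}.
\end{equation}

Since $\pi$ is non-trivial, it has no $k^2$-fixed vector, by the Howe--Moore theorem. By Mackey's theory, its restriction to $\til H_\beta\ltimes k^2$ is induced from an amenable subgroup. So $\pi|_{H_\beta}$ is tempered. Let $h\in C_c^\infty(\til H_\beta)$ and $f_2\in C_c^\infty(\til H)$, and put $T=\pi(f_2)\pi(X(t)^{-1})\pi(h)$. As $\gamma^\vee(t)$ commutes with $H_\beta$, we have $\|T\|\ll|t|^{-1+\eps}$. Take $R=|t|^\eps$ and $r=cR|t|^{-2}$, with $c$ large in terms of the support of $h$. Then
\[
P_R\,\pi(X(t)^{-1})\pi(h)(1-P_r)=0,
\]
and $\|\pi(f_2)(1-P_R)\|$ decreases faster than any power of $R$. Hence $\|T(1-P_r)\|$ decreases faster than any power of $|t|$, while \eqref{eq:mass} gives
\[
\|TP_r\pi(f)\|\ll|t|^{-1-(2m+2)\kappa_0+O(\eps)}.
\]
By factorisation this proves \eqref{eq:G2}, because $-X$ is conjugate to $X$.
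\end{proof}

\section{Fourier--Jacobi Representations}\label{sec:FJ}

Let $H$ be simple and not of type $A_1$. Identify $Z(k)$ with $k$ and fix a non-trivial character $\psi$ of $k$. For $y\in k^\times$, let $\omega_y$ be the Weil representation of $\Mp(V)\ltimes U(k)$ with central character $z\mapsto\psi(yz)$. We realise all the $\omega_y$ in one Schr\"odinger model. Let $\widehat M$ be the Baer sum of the covers of $M(k)$ obtained from $\til H$ and from $\Mp(V)$.

Let $\sigma$ be a representation of $\til M\ltimes U(k)$ without $Z$-fixed vectors. By the Stone--von Neumann theorem, there are representations $\sigma^\flat_y$ of $\widehat M$ and a measure on $k^\times$ such that
\begin{equation}\label{eq:SvN}
\sigma(mu)=\int^\oplus_{k^\times}\sigma_y^\flat(m)\otimes\omega_y(mu).
\end{equation}
We call $\sigma^\flat=\int^\oplus\sigma_y^\flat\otimes1$ the \emph{Fourier--Jacobi representation} of $\sigma$. It acts on the space of $\sigma$. If $\sigma$ is a representation of $\til H$, then \eqref{eq:SvN} also holds for all $m$ in the centraliser of $H_\beta$.

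Let $\cS_0$ be the space of Schwartz functions on $U(k)$ whose Fourier transform along $Z$ is supported in a compact subset of $k^\times$. The Weyl transform $\phi\mapsto(\omega_y(\phi))_y$ identifies $\cS_0$ with the smooth compactly supported families of operators with Schwartz kernels. So $\Mp(V)$ acts smoothly on $\cS_0$ by $\omega_y(m\cdot\phi)=\omega_y(m)\omega_y(\phi)$, and
\begin{equation}\label{eq:multiplier}
\sigma^\flat(m)\sigma(\phi)=\sigma(m)\sigma(m^{-1}\cdot\phi).
\end{equation}
There are $\phi_n\in\cS_0$ such that $\|\omega_y(\phi_n)\|\le1$ and $\omega_y(\phi_n)\to1$ strongly for every $y$.

All this applies equally to a finite product of local fields, provided that no factor of $Z$ has a fixed vector. The construction commutes with outer tensor products. The next lemma will be used in this generality.

\begin{lem}\label{lem:weak}
Let $\sigma$ and $\tau$ be representations of $\til M\ltimes U$ as above, and let $\tau_0$ be one on which $Z$ acts trivially. If $\sigma\prec\tau_0\oplus\tau$, then $\sigma^\flat\prec\tau^\flat$.
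\end{lem}

\begin{proof}
Let $f\in C_c(\widehat M)$. By \eqref{eq:multiplier}, $\sigma^\flat(f)\sigma(\phi_n)=\sigma(\Phi_n)$ for an integrable function $\Phi_n$ depending only on $f$ and $\phi_n$. The same identity holds for $\tau$, and $\tau_0(\Phi_n)=0$. Hence $\|\sigma^\flat(f)\sigma(\phi_n)\|\le\|\tau^\flat(f)\|$. Now let $n\to\infty$.
\end{proof}

Suppose that $k$ is archimedean. For a continuous embedding $\iota:k\to\CC$, the Lie algebra $\fn_\iota=\fn\otimes_{k,\iota}\CC$ is a direct factor of the complexified Lie algebra of $N(k)$. We call a representation \emph{non-singular} if $\cU(\fn_\iota)$ acts faithfully on its $N(k)$-smooth vectors for each $\iota$.

\begin{lem}\label{lem:nonsing}
Let $\sigma$ be a representation of $\til H$ without $Z$-fixed vectors. If $\sigma$ is non-singular, then so is $\sigma^\flat$.
\end{lem}

\begin{proof}
Let $e$ span $\mathfrak z_\iota$. An element $x\in\fn_{M,\iota}$ acts in every $\omega_y$ as $e^{-1}q(x)$, with $q(x)\in\cU(\fu_\iota)$ quadratic and independent of $y$. Let $\mathcal D$ be the dense subspace spanned by the vectors $\sigma(\phi)u$ with $\phi\in\cS_0$ and $u$ smooth for $N(k)$. It is stable under $\fn_\iota$, and $e$ is invertible on it. By \eqref{eq:multiplier} its vectors are smooth for $\sigma^\flat|_{N_M}$, and $d\sigma^\flat(x)$ acts on $\mathcal D$ as $x-e^{-1}q(x)$.

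Suppose that a non-zero $z\in\cU(\fn_{M,\iota})$ of degree $d$ acts by zero in $\sigma^\flat$. Substitute $x-e^{-1}q(x)$ for $x$ in $z$ and multiply by $e^d$. We get an element $z'\in\cU(\fn_\iota)$ that kills $\mathcal D$. It is non-zero, as it equals $e^dz$ plus terms of lower degree in $\fn_{M,\iota}$. Since $\mathcal D$ is dense, the formal adjoint of $z'$ kills all smooth vectors, and then so does $z'$. This is a contradiction.
\end{proof}

\begin{thm}\label{thm:local}
Let $H$ be simple of $k$-rank at least $2$, and let $\sigma$ be a representation of $\til H$ with $\kappa(\sigma)>0$. Then $\kappa(\sigma)\ge\half$ if and only if $\kappa(\sigma^\flat)\ge\half$.
\end{thm}

For $H=\SL_3$, the group $M$ is trivial and the second condition is empty.

\begin{proof}
Assume that $\kappa(\sigma^\flat)\ge\half$, and suppose that $\kappa=\kappa(\sigma)<\half$. Let $X\ne0$ be a cocharacter with $\beta(X)=0$. After replacing $X$ by a multiple, we have $X=X_1+X_0$, where $X_1$ is a cocharacter of $M$ and $X_0$ centralises $M$. Put $a=X(t)$ with $|t|\ge1$.

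Choose a Schwartz function $\eta$ on $Z(k)$ whose Fourier transform is $1$ near $0$. For $s\in k$ with $R=|s|\ge1$, put $\eta_s(z)=|s|^{-1}\eta(z/s)$. We write $\sigma(f_2)\sigma(a)\sigma(f_1)=T_1+T_2$, where
\[
T_1=\sigma(f_2)\sigma(a)\sigma(\eta_s)\sigma(f_1),\qquad
T_2=\sigma(f_2)\sigma(a)(1-\sigma(\eta_s))\sigma(f_1).
\]

First we bound $T_1$. The function $r\mapsto\sum_{\alpha\ne\pm\beta}|\alpha(X+r\beta^\vee)|$ is convex and even. Hence $\rho_\fh(X+r\beta^\vee)\ge\rho_\fh(X)+|r|$. Since $a$ commutes with $H_\beta$, the Cartan decomposition of $z\in Z(k)$ in $H_\beta(k)$ gives
\[
e^{\rho(Y(az))}\gg|t|^{\rho_\fh(X)}(1+|z|).
\]
We apply \eqref{eq:Herz} to $az$ and integrate against $|\eta_s|$. The result is
\begin{equation}\label{eq:low}
\|T_1\|\ll\bigl(|t|^{\rho_\fh(X)}R\bigr)^{-\kappa+\eps}.
\end{equation}

Next we bound $T_2$. Let $V^+$ and $V^-$ be the sums of the positive and of the negative weight spaces of $X$ in $V$. They are totally isotropic and dual to each other, and we regard them as abelian subgroups of $U(k)$. Let $\phi^\pm\in C_c^\infty(V^\pm)$. As a representation of the Heisenberg group $V^+V^-Z$, $\omega_y$ is a multiple of $L^2(V^+)$. On this space, $\omega_y(\phi^-)\omega_y(\phi^+)$ is a convolution by $\phi^+$ followed by a multiplication by $\widehat{\phi^-}(y\,\cdot)$. Its Hilbert--Schmidt norm is a constant times $|y|^{-\dim V^+/2}\|\phi^-\|_2\|\phi^+\|_2$. Conjugating the measure $\phi^+(v)\,dv$ by $a$ multiplies $\|\phi^+\|_2$ by $|t|^{-\rho_V(X)}$. Therefore
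\begin{equation}\label{eq:Weil}
\|\omega_y(\phi^-)\omega_y(a)\omega_y(\phi^+)\|\ll|y|^{-\dim V^+/2}\,|t|^{-\rho_V(X)}.
\end{equation}

By factorisation, we may assume that $f_1=\phi^+*h_1*f_1'$ and $f_2=f_2'*h_2*\phi^-$ with $h_i\in C_c^\infty(\til M)$. Omit the bounded factors $\sigma(f_i')$ from $T_2$. The remaining operator is decomposable in \eqref{eq:SvN}. Its component at $y$ is $1-\widehat\eta(sy)$ times
\[
\iint h_2(m_2)h_1(m_1)\,\sigma_y^\flat(m_2am_1)\otimes\Phi_y(m_2,m_1)\,dm_2\,dm_1,
\]
where
\[
\Phi_y(m_2,m_1)=\omega_y(m_2)\,\omega_y(\phi^-)\omega_y(a)\omega_y(\phi^+)\,\omega_y(m_1).
\]
The factor $1-\widehat\eta(sy)$ is bounded, and vanishes unless $|y|\gg R^{-1}$. The norm of $\Phi_y$ is bounded by \eqref{eq:Weil}. The unitary operator $\sigma_y^\flat(X_0(t))$ commutes with $\widehat M$ and can be taken out of the integral. For almost all $y$ we have $\kappa(\sigma_y^\flat)\ge\half$. So \eqref{eq:Herz} for $M$, together with \eqref{eq:half}, gives
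\begin{equation}\label{eq:high}
\|T_2\|\ll R^{\dim V}|t|^{-\rho_V(X)-\frac12\rho_\fm(X)+\eps}=R^{\dim V}|t|^{-\frac12\rho_\fh(X)+\eps}.
\end{equation}

Put $\delta=(\half-\kappa)/(\kappa+\dim V)$, which is positive and independent of $X$. Take $R\asymp|t|^{\delta\rho_\fh(X)}$. Then \eqref{eq:low} and \eqref{eq:high} show that $d_\sigma(X)\ge\kappa'\rho_\fh(X)$, where
\[
\kappa'=\kappa(1+\delta)=\half-\delta\dim V.
\]
By Proposition~\ref{prop:test}, $\kappa(\sigma)\ge\kappa'>\kappa$. This is a contradiction.

Conversely, assume that $\kappa(\sigma)\ge\half$. Let $A_M\subset A$ be the maximal split torus of $M$, and use the Schr\"odinger model of an $A_M$-stable polarisation. Let $\xi\ge0$ be a Schwartz function of norm $1$ with $\xi(0)>0$. For $a\in A_M(k)$, the number $\langle\omega_y(a)\xi,\xi\rangle$ depends only on the square class of $y$, and its absolute value is $\gg e^{-\rho_V(\log|a|)}$. Let $\phi\in\cS_0$ be such that $\omega_y(\phi)$ is $b(y)$ times the projection onto $\xi$, where $b$ is supported in one square class. The vectors $u=\sigma(\phi)\sigma(f)u_0$ with $f\in C_c^\infty(\til H)$ span a dense subspace of $\int^\oplus\sigma_y^\flat\otimes\xi$, and $\sigma^\flat$ is a multiple of this subrepresentation.

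Let $m_1,m_2$ lie in a compact subset of $\widehat M$ and put $u_i=\sigma^\flat(m_i)u$. For $y$ in the support of $b$,
\[
\langle\sigma(a)u_1,u_2\rangle=\langle\omega_y(a)\xi,\xi\rangle\,\langle\sigma^\flat(m_2^{-1}am_1)u,u\rangle.
\]
By \eqref{eq:multiplier}, $u_i=\sigma(m_i)\sigma(m_i^{-1}\cdot\phi)\sigma(f)u_0$. The functions $m_i^{-1}\cdot\phi$ stay in a bounded set of Schwartz functions, and translation by an element of $U(k)$ changes $\varphi_{\rho/2}$ by at most a polynomial factor. So \eqref{eq:Herz} shows that the left side is $O(\varphi_{\rho/2}(a))$. By \eqref{eq:half}, the vector $u$ satisfies condition (3) of Lemma~\ref{lem:Herz} for the group $M$ and the weight $\half\rho_\fm$.
\end{proof}

\begin{rmk}
The use of the Weil representation to estimate matrix coefficients goes back to \cite{How}, and is developed in \cite{DHL,LZ,LS,Sal2}. Here the gain $R^{-\kappa}$ in \eqref{eq:low} lets us add the rates of decay of $\omega_y$ and of $\sigma^\flat$ without loss, even where their sum exceeds the tempered rate for $M$.
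\end{rmk}

\section{Automorphic Families}\label{sec:families}

We now work over $F$. For a cover $\til J$ of $J(\AA)$, let $L^2[\til J]$ be the genuine part of $L^2(J(F)\backslash\til J)$. We need the restriction principle of Burger and Sarnak \cite{BuS} for covers and for non-reductive subgroups. Their argument applies, and we include it.

\begin{lem}\label{lem:BS}
Let $G$ be a simply connected semisimple $F$-group with a cover $\til G$. Let $J\to G$ be a homomorphism from a connected $F$-group without non-trivial characters, and let $\til J$ be the induced cover. For every finite set $S$ of places, $L^2[\til G]\prec L^2[\til J]$ as representations of $\til J(F_S)$.
\end{lem}

\begin{proof}
Both $[G]$ and $[J]$ carry invariant probability measures. Choose a finite place $w\notin S$ at which $G$ splits and a compact open subgroup $K_w$ of $G(F_w)$, with volume $1$. Let $g_n\in G(F_w)$ tend to infinity in every simple factor. For $\Psi\in C_c([G])$, put $\Psi_n(x)=\int_{K_w}\Psi(xcg_n)\,dc$. By strong approximation and the Howe--Moore theorem, $\Psi_n$ tends weakly in $L^2$ to the constant $\int\Psi$. The $\Psi_n$ are uniformly bounded and equicontinuous, so they also converge pointwise.

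Let $\xi\in L^2[\til G]$ be continuous with compact support and let $j\in\til J(F_S)$. Take $\Psi(x)=\xi(xj)\overline{\xi(x)}$ and integrate $\Psi_n$ over $[J]$. With $\xi_{c,n}(x)=\xi(xcg_n)$, we get
\[
\langle j\xi,\xi\rangle_{[G]}=\lim_{n\to\infty}\int_{K_w}\langle j\xi_{c,n},\xi_{c,n}\rangle_{[J]}\,dc.
\]
The convergence is bounded in $j$. Integrating against $f^**f$ gives the required inequality of operator norms.
\end{proof}

The next proposition collects the known results in rank one. Write $L_0^2[\til H]$ for the orthogonal complement of the constants if the cover is trivial, and for $L^2[\til H]$ otherwise.

\begin{prop}\label{prop:rankone}
Let $H=\SL_2$, with any cover and any place $v$. Alternatively, let $H$ be a quasi-split $\SU_3$, with the trivial cover and a place $v$ at which $H$ is not split. Then the representation of $\til H(F_v)$ on $L_0^2[\til H]$ has $\kappa\ge\half$.
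\end{prop}

\begin{proof}
The continuous spectrum is tempered. So it suffices to see that the local components of the discrete spectrum of $L_0^2[\til H]$ have Langlands exponent at most $\rho/2$. By \cite{Moo}, a cover of $\SL_2(\AA)$ is trivial or metaplectic.

For the trivial cover, the claim is the bound $1/4$ of Gelbart and Jacquet \cite{GJ} for cusp forms on $\GL_2$.

For the metaplectic cover, normalise $\rho$ to be $1$. By Waldspurger \cite{Wal}, a discrete representation either consists of elementary theta functions or corresponds to a cuspidal representation of $\PGL_2$. In the first case the exponents are at most $\half$. In the second case a non-tempered local component is induced from $\chi|\cdot|^s$, twisted by the Weil index, where the corresponding representation of $\PGL_2$ is induced from $(\chi|\cdot|^s,\chi^{-1}|\cdot|^{-s})$. The latter is unitary and generic, so $|s|<\half$.

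For $\SU_3$, we may pass to $\rU_3$. Let $E/F$ be the quadratic extension, so that $\rho$ corresponds to $|\cdot|_E$. By Rogawski \cite[Chapter~13]{Rog}, a discrete representation of dimension greater than one either has a generic unitary base change to $\GL_3$, or lies in the $A$-packet of a character of $\rU_2\times\rU_1$. The exponents are less than $\half$ in the first case. They are $0$ or $\half$ in the second.
\end{proof}

Let $H$ be simple over $F$, with a cover $\til H$. An \emph{automorphic family} is a collection of non-zero representations $\sigma_v$ of $\til H(F_v)$, one for each place, such that
\[
\sigma_v\otimes\sigma_w\prec L^2[\til H]
\]
whenever $v$ and $w$ lie over different places of $\QQ$. The $\sigma_v$ need not be irreducible. Suppose that a group $\R_{F'/F}H'$, with $H'$ simple over $F'$, maps to $H$. For a place $v'$ of $F'$ over $v$, restrict $\sigma_v$ to $\til H'(F'_{v'})$. By Lemma~\ref{lem:BS}, these restrictions form an automorphic family for $\til H'$ over $F'$.

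\begin{thm}\label{thm:family}
Let $H$ be simple, and assume that the cover is trivial if $H$ has type $A_{2n}$. Let $(\sigma_v)$ be an automorphic family satisfying one of the following conditions.
\begin{enumerate}
\item $\sigma_v$ is non-singular at every archimedean place.
\item $\kappa(\sigma_v)\ge\half$ at some place.
\end{enumerate}
Then $\kappa(\sigma_v)\ge\half$ at every place.
\end{thm}

\begin{proof}
First we show that no $\sigma_v$ has a $Z$-fixed vector. Restrict the family to $H_\beta$, and let $v,w$ lie over different places of $\QQ$. Then $\sigma_v\otimes\sigma_w$ is the sum of a trivial representation, which may be zero, and of a representation weakly contained in $L_0^2[\til H_\beta]$. By Proposition~\ref{prop:rankone}, the second summand has no $Z(F_v)$-fixed vector. So if $u\ne0$ is a $Z(F_v)$-fixed vector of $\sigma_v$, then $u\otimes\sigma_w$ lies in the first summand, and $Z(F_w)$ acts trivially in $\sigma_w$. Repeating the argument with $w$ in place of $v$, we find that $Z$ acts trivially at every place. This contradicts each of (1) and (2).

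The first summand is therefore always zero, and $\kappa(\sigma_v|_{H_\beta})\ge\half$ for all $v$. This proves the theorem for $H=\SL_2$. In general it gives $\kappa(\sigma_v)>0$, by Lemma~\ref{lem:positive}.

Let $H$ have type $A_2$. At the places where $H$ splits we apply Theorem~\ref{thm:local}. At the other places $\sigma_v$ has no invariant vector, so $\sigma_v\prec L_0^2[\til H]$ and we apply Proposition~\ref{prop:rankone}.

In the remaining cases, $H$ has $F$-rank at least $2$. We argue by induction on $\dim H$, over all number fields at once. Let $J=M\ltimes U$, and let $\widehat M$ be the Baer sum of the covers of $M(\AA)$ obtained from $\til H$ and from $\Mp(V)(\AA)$. Fourier expansion along $[Z]$ and multiplication by theta functions give the standard decomposition (compare \cite[Section~1]{Ike})
\[
L^2[\til J]=L^2[\til J]^{Z(\AA)}\oplus\bigoplus_{y\in F^\times}L^2[\widehat M]\otimes\omega_y,
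\]
where now $\omega_y$ is the global Weil representation. By Lemmas~\ref{lem:BS} and~\ref{lem:weak}, we have $\sigma_v^\flat\otimes\sigma_w^\flat\prec L^2[\widehat M]$ whenever $v$ and $w$ lie over different places of $\QQ$.

Write $M=\prod_i\R_{F_i/F}H_i$ with $H_i$ simple over $F_i$. The $\sigma_v^\flat$ restrict to an automorphic family for each $H_i$. This family inherits (1) by Lemma~\ref{lem:nonsing}, or (2) by Theorem~\ref{thm:local}. The assumption on the cover is inherited too. Indeed, by \eqref{eq:types}, $H_i$ has type $A_{2n}$ only if $H$ has type $A_{2n+2}$. In that case $M$ is a special linear or special unitary group, embedded in $\Sp(V)$ in the standard way, and the metaplectic cover splits over it \cite{Kud}. By induction, $\kappa(\sigma_v^\flat)\ge\half$ for all $v$. Theorem~\ref{thm:local} completes the proof.
\end{proof}

\begin{rmk}
The groups $\SL_2$ and $\SU_3$ also serve as base cases in Clozel's proof of property $(\tau)$ \cite{Clo1}. The idea of comparing two places by restricting a tensor product to a subgroup appears in \cite{Clo2}.
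\end{rmk}

The local components of an irreducible subrepresentation of $L^2([H])$ form an automorphic family. So we get the following at once.

\begin{thm}\label{thm:purity}
Let $H$ be simple and let $\pi$ be an irreducible subrepresentation of $L^2([H])$. If $\pi_v$ is almost $L^4$ for one place $v$, then it is almost $L^4$ for every place $v$.
\end{thm}

\section{Cuspidal Representations}\label{sec:cusp}

Let $G$ be a connected semisimple $F$-group, not necessarily quasi-split, and let $\pi$ be an irreducible cuspidal automorphic representation of $G(\AA)$ or of a cover. Let $(\ ,\ )$ be the Killing form and let $\psi$ be a non-trivial character of $F\backslash\AA$. For an $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fg(F)$, let $\fg_j$ be the $j$-eigenspace of $\operatorname{ad}h$ and put $N_h=\exp\fg_{\ge2}$. The Fourier coefficient attached to the triple is
\[
\ell(\xi)=\int_{[N_h]}\xi(n)\,\overline{\psi\bigl((f,\log n)\bigr)}\,dn,\qquad\xi\in\pi^\infty.
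\]
Gomez, Gourevitch and Sahi \cite[Section~8]{GGS} prove that, for cuspidal $\pi$, a nilpotent orbit which is maximal among those with $\ell\ne0$ is \emph{$F$-distinguished}. This means that it does not meet the Lie algebra of a Levi subgroup of any proper parabolic $F$-subgroup. We use only the existence of an $F$-distinguished $f$ with $\ell\ne0$.

\begin{prop}\label{prop:nonsingular}
Let $N_0$ be the unipotent radical of a minimal parabolic $F$-subgroup of $G$. For every embedding $\iota:F\to\CC$, the algebra $\cU(\fn_{0,\iota})$ acts faithfully on $\pi^\infty$.
\end{prop}

\begin{proof}
Choose a triple with $f$ being $F$-distinguished and $\ell\ne0$. After conjugation by $G(F)$, we may assume that $h$ is dominant, so that $\fn_0\subset\fg_{\ge0}$. The centraliser $\fg^f$ lies in $\fg_{\le0}$. Hence $\fn_0\cap\fg^f$ lies in the reductive centraliser of the triple. It is defined over $F$ and consists of nilpotent elements. If it were non-zero, the Jacobson--Morozov theorem would give a non-trivial split torus centralising $f$, and $f$ would not be $F$-distinguished. So $\fn_0\cap\fg^f=0$. This says that the map
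\[
G\to\fn_0^*,\qquad g\mapsto(\Ad(g)f,\ \cdot\ )|_{\fn_0},
\]
has surjective differential at the identity. It is therefore dominant.

Let $I$ be the annihilator of $\pi^\infty$ in $\cU(\fg_\iota)$. It is stable under $\Ad G(\CC)$. Suppose that it contains a non-zero element of $\cU(\fn_{0,\iota})$, of degree $d$. The symbol of this element is a non-zero polynomial on $\fn_{0,\iota}^*$. By dominance, some conjugate $z\in I$ has a symbol $p$ with $p(f)\ne0$. Replacing $z$ by its component of weight $2d$ under $\operatorname{ad}h$ does not change $p(f)$, so we may assume that $z$ has this weight.

Write $z$ in a Poincar\'e--Birkhoff--Witt basis with the factors in order of decreasing weight. Each monomial is either a product of $d$ elements of $\fg_{2,\iota}$, or begins with an element of weight at least $3$. There is a constant $c\ne0$ such that $\ell(x\xi)=c\,(f,x)\,\ell(\xi)$ for $x\in\fg_{\ge2,\iota}$, and $(f,x)=0$ if $x$ has weight at least $3$. Hence $0=\ell(z\xi)=c^dp(f)\ell(\xi)$ for all $\xi$. This is a contradiction.
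\end{proof}

\begin{rmk}
For classical groups, the non-singularity of cusp forms is due to Li \cite{Li}, in terms of Howe's rank. The last paragraph of the proof is a form of Matumoto's relation between Whittaker vectors and associated varieties \cite{Mat}.
\end{rmk}

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group over $F$ and let $\pi$ be an irreducible unitary cuspidal automorphic representation of $G(\AA)$. Let $H\to G$ be an $F$-homomorphism with finite kernel, where $H$ is simply connected, semisimple and quasi-split. Then for every place $v$,
\[
\kappa(\pi_v|_{H(F_v)})\ge\half .
\]
In particular, if $G$ is quasi-split, then $\pi_v$ is almost $L^4$ modulo the centre. The local components of genuine cuspidal representations of $\Mp_{2n}(\AA)$ are also almost $L^4$.
\end{thm}

\begin{proof}
The map from $H$ factors through the simply connected cover $G_{\mathrm{sc}}$ of the derived group of $G$. Restriction of functions gives an irreducible cuspidal representation $\pi'$ of $G_{\mathrm{sc}}(\AA)$ such that $\pi_v|_{G_{\mathrm{sc}}(F_v)}$ is a finite sum of conjugates of $\pi'_v$ by elements of $G_{\mathrm{ad}}(F_v)$. By weak approximation, these elements can be taken in $G_{\mathrm{ad}}(F)$. So each summand is a local component of a cuspidal representation, and we may assume that $G=G_{\mathrm{sc}}$.

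It suffices to treat each factor of $H$, so let $H=\R_{F'/F}H'$ with $H'$ simple. By Lemma~\ref{lem:BS}, the restrictions of the $\pi_v$ to the groups $H'(F'_{v'})$ form an automorphic family. The image of $N$ is a unipotent $F$-subgroup of $G$, so it lies in the unipotent radical of a minimal parabolic $F$-subgroup. By Proposition~\ref{prop:nonsingular}, the family is non-singular at every archimedean place. Now apply Theorem~\ref{thm:family}. For quasi-split $G$ we take $H=G_{\mathrm{sc}}$. For the metaplectic group we take $H=G=\Sp_{2n}$ with its non-trivial cover.
\end{proof}

\section{Application to Hecke Operators and Global Arthur Packets}\label{sec:appl}

Let $\pi_v$ be a spherical representation with parameter $\nu\in\fa_\CC^*$, chosen so that $\Re\nu$ is dominant. It is a Langlands quotient with exponent $\Re\nu$. By Langlands' limit formula for matrix coefficients,
\begin{equation}\label{eq:Langlands}
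d_{\pi_v}(X)\le(\rho-\Re\nu)(X)
\end{equation}
for every fundamental coweight $X$.

\begin{cor}\label{cor:Hecke}
Let $G$ be a quasi-split semisimple group over $F$.
\begin{enumerate}
\item If $\pi$ is cuspidal and $\pi_v$ is spherical with parameter $\nu$, then $\Re\nu$ lies in the convex hull of $W\rho/2$.
\item Let $K_v$ be a hyperspecial subgroup of $G(F_v)$. The Hecke operator $T$ of $K_vgK_v$ has norm at most $C(\deg T)^{3/4}$ on the space of cusp forms. Here $\deg T=|K_vgK_v/K_v|$, and $C$ depends only on $G$.
\item Let $F=\QQ$ and let $G$ be simply connected. Every eigenvalue of the Laplacian on the cusp forms of a congruence quotient of the symmetric space of $G(\RR)$ is at least $\frac34|\rho|^2$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem~\ref{thm:main} and \eqref{eq:Langlands} give $\Re\nu(X)\le\half\rho(X)$ for all fundamental coweights. This is (1). The eigenvalue in (3) is $|\rho|^2-|\Re\nu|^2+|\operatorname{Im}\nu|^2$, so (3) follows.

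The image of $G_{\mathrm{sc}}(F_v)$ has finite index in $G(F_v)$. Hence the smooth coefficients of $\pi_v$ are $O(\varphi_{\rho/2+\eps\rho})$ on $G(F_v)$. The spectral radius argument in Lemma~\ref{lem:Herz} does not use simple connectedness, and it gives $\|T\|\le(\deg T)\varphi_{\rho/2}(g)$. As $\rho/2$ is regular, Macdonald's formula shows that $\varphi_{\rho/2}(g)\ll e^{-\rho(Y(g))/2}$ uniformly in $v$. Finally $\deg T\asymp e^{2\rho(Y(g))}$, again uniformly in $v$.
\end{proof}

\begin{rmk}\label{rmk:sharp}
The exponent $4$ in Theorem~\ref{thm:main} and the exponent $3/4$ in (2) cannot be lowered. On $\Sp_{2n}$ we have $\rho(X_1)=n$ for $X_1=(1,0,\dots,0)$. There are cuspidal theta lifts from $\mathrm O_n$ with $\Re\nu(X_1)=n/2$ at almost all places. They were constructed for $n=2$ over any number field in \cite{HPS}, and for all even $n$ over $\QQ$ in \cite{PSR}. See also \cite[Section~5]{JL}. By \eqref{eq:Langlands}, they have $\kappa(\pi_v)=\half$. We do not claim that $4$ is optimal for each individual group.
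\end{rmk}

Global $A$-packets have not been constructed for general $G$. So we state the consequence for them at a single place, in a form that does not depend on their existence.

\begin{cor}\label{cor:Arthur}
Let $G$ be quasi-split and semisimple, and let $\pi$ be cuspidal. Let $v$ be a finite place at which $G$ splits and $\pi_v$ is unramified. Suppose that the $L$-parameter of $\pi_v$ is
\[
w\mapsto\phi_v\bigl(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2})\bigr)
\]
for some $\phi_v:W_{F_v}\times\SL_2(\CC)\to\check G$, not necessarily bounded on $W_{F_v}$. Then $h_\phi=d\phi_v(\operatorname{diag}(1,-1))$ is conjugate to an element of the convex hull of $W\rho$.
\end{cor}

\begin{proof}
The element $\Re\nu$ is conjugate to $\nu_0+\half h_\phi$, where $\nu_0$ commutes with $\phi_v(\SL_2(\CC))$. So it is also conjugate to $\nu_0-\half h_\phi$. By unitarity it is conjugate to its negative, and hence to $-\nu_0+\half h_\phi$. Thus $\half h_\phi$ lies in the convex hull of $W\Re\nu$. Now apply Corollary~\ref{cor:Hecke}(1).
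\end{proof}

The principal $\SL_2$ has $h_\phi=2\rho$. So a global $A$-packet cannot contain a cusp form if its $\SL_2$ exceeds one half of the principal one on some fundamental coweight.

\begin{rmk}
For classical groups, Theorem~\ref{thm:main} explains the role of the Witt index in \cite{Wu}. Let $G$ be the isometry group of a space of dimension $D\ge3$ and Witt index $r\ge1$. Take for $H$ the simply connected semisimple group attached to a subspace of Witt index $r$ and dimension $D_0$, where $D_0$ is $D$, $\min(D,2r+1)$ or $\min(D,2r+2)$ in the symplectic, unitary or orthogonal case respectively. Then $H$ is quasi-split. At an unramified place, Theorem~\ref{thm:main} and \eqref{eq:Langlands} give $\Re\nu(X_1)\le\rho_\fg(X_1)-\half\rho_\fh(X_1)$. So every factor $(\tau,b)$ of the parameter of a cusp form satisfies
\[
b\le\half D+1,\qquad b\le D-\half(D_0-1),\qquad b\le D-\half D_0
\]
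in the three cases. As $b$ is an integer, these are the bounds of \cite[Theorem~5.1]{Wu}, except for the split even orthogonal groups, where her bound is smaller by one.
\end{rmk}

\end{document}
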